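\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\Q{\mathbb Q}
\def\Id{\mathrm{Id}}\def\Sp{\mathrm{Sp}}\def\poly{\mathrm{poly}}
\def\eps{\varepsilon}

\begin{document}
\title{Computing the Teichm\"uller polynomial in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an algorithm that turns a word representing a pseudo-Anosov class, on any orientable surface, into an invariant train track and a product formula for the Teichm\"uller polynomial. Its running time is polynomial in both the length of the word and the complexity of the surface. The formula gives, in polynomial time, the topology and the stretch factor of any fiber in the fibered cone. In contrast, extracting one coefficient is $\#\mathrm P$-hard, already for braids.
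\end{abstract}
\maketitle

\section{Introduction}

Let $f$ be a pseudo-Anosov class, with stretch factor $\lambda$, on a compact connected orientable surface $S$ of genus $g$ with $n$ boundary components. Put $\xi=3g-3+n\geq1$. When the mapping torus $M$ has $b_1(M)\geq2$, the given fibration is one of infinitely many in the cone over a fibered face $F$. McMullen's Teichm\"uller polynomial $\Theta_F$ determines this cone and all the stretch factors in it \cite{Mc}.

Lanneau and Valdez \cite{LV} express $\Theta_F$ as the characteristic polynomial of a product of elementary matrices, when $S$ is a punctured disc and $f$ is supplied as a loop in a folding automaton. Other families are treated in \cite{BW,BL,Ra}. Parlak \cite{Par}, building on Landry, Minsky and Taylor \cite{LMT}, gave an algorithm for every fibered face, which starts from the veering triangulation of Agol \cite{Ag}. As far as we know, no polynomial bound has been proved for computing $\Theta_F$ from a word, nor for finding an invariant train track uniformly in $S$.

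Three results come close. Baroni \cite{Ba} recognizes pseudo-Anosov classes in time polynomial in the word length and in $\xi$. Margalit, Strenner, Taylor and Yurtta\c s \cite{MSTY} compute $\lambda$ and the invariant foliations within such a bound; the track they return carries the foliation but need not be invariant. Bell \cite{Be} bounds the preperiod of Agol's splitting sequence polynomially on a fixed surface with marked points, with a constant that depends on the surface.

Our input is a word $g_1^{k_1}\cdots g_\ell^{k_\ell}$ in the standard twists and half twists (for a disc, the Artin generators), with exponents written in binary. Its \emph{size} is $N=\xi+\sum_i(1+\log_2|k_i|)$. We write $\poly$ for a polynomial that depends on nothing, in particular not on $S$. The group $H$ and the variable $u$ are recalled in Section~\ref{s:back}.

\begin{theorem}\label{t:main}
There is a deterministic algorithm which, given $S$ and a word of size $N$ representing a pseudo-Anosov class $f$, returns the following in time $\poly(N)$.
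\begin{enumerate}
\item An invariant train track $\rho$ with $O(\xi)$ branches, and a sequence of $m=O(\xi^3(1+\log\lambda))$ splits and powers of Dehn twists leading from $\rho$ to $f(\rho)$.
\item If $b_1(M)\geq2$, matrices $M_1,\dots,M_m,R,B$ over $\Z[H]$, of order $O(\xi)$, such that
\begin{equation}\label{e:main}
\Theta_F=\frac{\det(u\cdot\Id-R\,M_m\cdots M_1)}{\det(u\cdot\Id-B)}.
\end{equation}
The matrices $R$ and $B$ are monomial, with nonzero entries in $H$ and $\pm H$ respectively. Each entry of $M_i-\Id$ is a sum of at most two terms $h(1+x+\dots+x^{k-1})$, where $h,x\in H$ and $k$ are written in binary.
\end{enumerate}
\end{theorem}

The formula can be used without expanding it. It can also be expanded whenever the result is known to be short.

\begin{theorem}\label{t:use}
Suppose that $b_1(M)\geq2$, and let $\alpha\in H^1(M,\Z)$ be written in binary in the coordinates of \eqref{e:main}.
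\begin{enumerate}
\item In time polynomial in $N$ and the size of $\alpha$, one can decide whether $\alpha$ lies in the open cone over $F$. If it does and is primitive, one can compute the genus, the number of boundary components and the singularity data of its fiber. One can compute $\log\lambda(\alpha)$ to within $2^{-p}$ in time polynomial also in $p$.
\item Given a bound $T$ on the number of terms of $\Theta_F$, one can list these terms in time $\poly(N,T)$. For an $n$-braid with $\ell$ letters $\sigma_i^{\pm1}$ whose permutation has $c$ cycles, no bound need be supplied and the time is $(n\ell)^{O(c)}$.
\end{enumerate}
\end{theorem}

One would like to list the terms, or at least to find any given one, in polynomial time in all cases. The first is impossible, and the second is impossible unless $\mathrm P=\mathrm{NP}$.

\begin{theorem}\label{t:hard}
Computing a prescribed coefficient of $\Theta_F$ is $\#\mathrm P$-hard for pure pseudo-Anosov braids written in the letters $\sigma_i^{\pm1}$. For every $q$ there is such a braid, with $2q+4$ strands and $O(q^2)$ letters, for which $\Theta_F$ has at least $2^{q-1}$ terms.
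\end{theorem}

Our train tracks are canonical, and this has the following consequence.

\begin{corollary}\label{c:conj}
Conjugacy of two pseudo-Anosov classes, or of two pseudo-Anosov braids, given by words of size at most $N$, can be decided in time $\poly(N)$.
\end{corollary}

Deciding conjugacy by splitting sequences goes back to Mosher, Hamenst\"adt and Agol; see \cite{Ag,Be}. A polynomial algorithm for $4$-braids is given in \cite{CW}, and polynomial algorithms for a fixed surface have been announced by Bell and Webb and by Margalit, Strenner and Yurtta\c s. The point of the corollary is the dependence on $\xi$. We have not tried to optimize any of the polynomials.

\subsection*{Reader's guide}
Section~\ref{sec2} collects the results we quote. In Section~\ref{s:split} we accelerate Agol's splitting sequence. Section~\ref{s:constr} contains the main estimate, which bounds how far one must split before the sequence is periodic. Section~\ref{s:comp} proves Theorem~\ref{t:main}, Theorem~\ref{t:use}(2) and Corollary~\ref{c:conj}. Section~\ref{s:fiber} treats the other fibers, and Section~\ref{s:hard} constructs the braids of Theorem~\ref{t:hard}.

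\section{Fibered faces and the Teichm\"uller polynomial}\label{s:back}\label{sec2}

Mapping classes preserve orientation and may permute the boundary components. Isotopies need not fix the boundary. Let $\mu$ be the attracting measured lamination, so that $f(\mu)=\lambda\mu$. It is minimal, it fills $S$, and it has no closed leaf. For every essential curve $a$, the sequence $\lambda^{-k}f^k(a)$ converges to a positive multiple of $\mu$ \cite[expos\'e 12]{FLP}.

\subsection{The determinant formula}
Let $H=\mathrm{Hom}(H^1(S,\Z)^f,\Z)$, let $\widetilde S$ be the corresponding cover, and choose a lift $\tilde f$. Then $G=H_1(M,\Z)/\mathrm{Torsion}$ is the product of $H$ and the cyclic group generated by $u\colon(x,\theta)\mapsto(\tilde f(x),\theta-1)$. A point with $\tilde f^k(x)=hx$ gives a closed orbit of the suspension flow, which we orient so that its class is $u^kh^{-1}$.

Suppose that $\rho$ is a train track carrying $\mu$ with the same complementary regions, and that $f$ is represented by a train track map of $\rho$. Choose a lift of each branch and each switch. Row $e$ of the matrix $A$ over $\Z[H]$ lists the lifted branches traversed by the image of $\tilde e$. The matrix $B$ records the action on switches, with a minus sign when the two sides of a switch are exchanged.

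\begin{theorem}[\cite{Mc}]\label{t:mc}
Suppose that $b_1(M)\geq2$.
\begin{enumerate}
\item $\Theta_F=\det(u\cdot\Id-A)/\det(u\cdot\Id-B)$.
\item Let $u^d$ be the leading term of $\Theta_F$ in $u$. A class $\alpha$ lies in the open cone over $F$ if and only if $\alpha(u^d)>\alpha(\gamma)$ for every other monomial $\gamma$ of $\Theta_F$.
\item For integral $\alpha$ in this cone, $\lambda(\alpha)$ is the largest root of the specialization of $\Theta_F$ under $\gamma\mapsto X^{\alpha(\gamma)}$.
\end{enumerate}
\end{theorem}

By Fried's theorem \cite[expos\'e 14]{FLP}, every integral class in the open cone is dual to a cross-section of the suspension flow, and its monodromy is the first return map. In particular it is positive on closed orbits.

We also need a test for equality of mapping classes.

\begin{lemma}\label{l:test}
A mapping class $\phi$ that fixes the measured lamination $\mu$ and acts trivially on $H_1(S,\Z)$ is trivial.
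\end{lemma}
\begin{proof}
The group $\langle f\rangle$ has finite index in the stabilizer of the ray of $\mu$ \cite{McC}, so $\phi$ has finite order. Its Lefschetz number is $\chi(S)<0$, whereas a nontrivial orientation-preserving isometry has nonnegative Lefschetz number.
\end{proof}

\subsection{Coordinates and sizes}
Fix a pants decomposition $P$. The Dehn--Thurston coordinates of a measured lamination consist of an intersection number and a twisting number for each curve of $P$. We use two standard facts.

\begin{enumerate}
\item[(D1)] An elementary change of the decomposition, or of its marking, alters boundedly many coordinates by one of finitely many rational piecewise linear maps. The $k$-th power of a twist or half twist about a pants curve acts linearly, with coefficients $O(|k|)$. See \cite[Addendum]{PH} and \cite{Pe2}.
\item[(D2)] Each twisting number is a fixed rational piecewise linear function of the intersection numbers with boundedly many curves. Each of these is a pants curve after boundedly many moves of the above kinds \cite[expos\'es 6 and 11]{FLP}.
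\end{enumerate}

The curve of each standard generator becomes a pants curve after $\poly(\xi)$ elementary moves. So $f$ is a composition of $\poly(N)$ moves as in (D1). This is all we use about the input, together with the action of $f$ on $H_1(S,\Z)$, which is computed by multiplying matrices.

Call an integer \emph{moderate} if its absolute value is at most $2^{\poly(N)}$. By (D1), the intersection number $i(P,f(P))$ is moderate. An element of $\Z[\lambda]$ is moderate if its coefficients in the power basis are.

\begin{lemma}\label{l:size}
The minimal polynomial of the algebraic integer $\lambda$ has degree at most $2\xi$ and moderate coefficients. One can scale $\mu$ so that its coordinates are moderate elements of $\Z[\lambda]$. A nonzero moderate element has absolute value at least $2^{-\poly(N)}$.
\end{lemma}
\begin{proof}
At each move choose a closed linear piece containing the current coordinates of $\mu$. This gives a polyhedral cone containing $\mu$ on which $f$ acts by a rational matrix $L$. The matrix and the inequalities defining the cone have polynomial size. Since $\lambda$ is an eigenvalue of $L$, the first claim follows.

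Consider the equation $Lx=\lambda x$, together with the equalities given by those inequalities that are sharp at $\mu$. A solution close to $\mu$ lies in the cone, so it is a lamination with $f(x)=\lambda x$, hence a multiple of $\mu$. Thus the solution space is a line, and Cramer's rule gives the second claim. For the third, the norm of the element is a nonzero integer and all its conjugates are at most $2^{\poly(N)}$ in modulus.
\end{proof}

In particular, moderate elements can be compared in polynomial time.

\section{Elementary operations on train tracks}\label{s:split}

In Sections~\ref{s:split}--\ref{s:fiber}, train tracks are trivalent, carry $\mu$ with positive weights, and are taken up to isotopy. They have at most $r=O(\xi)$ branches. Each switch has one large and two small half-branches, and a branch is \emph{large} if both its halves are. A heaviest branch is large. The weights determine how a large branch is split: to the left, to the right, or centrally \cite{PH}. We identify the new diagonal with the old branch. A split then lowers the weight of this branch, or deletes it, and changes no other weight.

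An \emph{unzipping} is a sequence of splits and shifts. It never increases the least weight. If a fibered neighborhood of $\tau'$ lies in one of $\tau$, with each tie inside a tie, then $\tau'$ is an unzipping of $\tau$ (\cite[Lemma 2.1]{PaPe}, \cite[Chapter 2]{PH}).

\subsection{Splitting down to a threshold}
Given $\eps>0$, call a branch \emph{heavy} if its weight is at least $\eps$, and \emph{light} otherwise. We split heavy large branches until none is left. This is Agol's maximal splitting \cite{Ag}, performed in any order. The idea of replacing a spiral by a power of a twist is due to Agol, Hass and Thurston \cite{AHT}. We use a version that preserves the outcome of the splitting.

\begin{lemma}\label{l:fast}
Suppose that all weights of $\tau$ are less than $2\eps$. Then a sequence of splits of heavy branches makes all branches light, and it can be grouped into $O(r^3)$ moves. Each move is a single split, or a power of a Dehn twist about an embedded smooth circle of the track.
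\end{lemma}
\begin{proof}
At each switch at most one small half-branch is heavy, and in that case the large one is heavy too. So the heavy branches form disjoint embedded smooth paths and circles. Their number never increases. It suffices to lower it in $O(r^2)$ moves.

Let $C$ be one of these paths or circles. Its heaviest branch is large. Consider splitting a large branch $e\subset C$, of weight $w$. If $C$ stops at an end of $e$, the diagonal is lighter than one of the two light branches at that end. Otherwise light branches, of weights $x$ and $y$, are attached at the two ends of $e$. If they are on the same side of $C$, the diagonal has weight $|x-y|<\eps$. If they are on opposite sides, it has weight $|w-x-y|$, and it is heavy only if $w-x-y\geq\eps$. In this last case the two switches slide past each other along $C$; call this a \emph{swap}. Every split other than a swap lowers the number of heavy branches.

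Direct each switch of $C$ towards its large half-branch. Swaps preserve directions, and they exchange switches that face each other. On a path, each pair swaps at most once.

On a circle, both directions occur. Each switch meets the oppositely directed ones in cyclic order, so the numbers of swaps of any two opposite pairs differ by at most $2$. If some opposite pair is attached on the same side of $C$, it never swaps, and there are $O(r^2)$ swaps in all.

In the remaining case, the switches on one side of $C$ point forwards and those on the other side point backwards. By the switch conditions, the light half-branches on the two sides have the same total weight $s$. Slide the forward switches once around $C$. This round of $O(r^2)$ splits applies a Dehn twist about $C$ to the track and lowers every weight on $C$ by $s$. Let $w_0$ be the least weight on $C$, and put $k=\lfloor(w_0-\eps)/s\rfloor$. Since splits only lower weights, the first $k$ rounds consist of swaps, and we perform them as one move. During the next round the number of heavy branches drops.
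\end{proof}

Distinct large branches have no common switch, so their splits commute. By Lemma~\ref{l:fast}, applied at thresholds $2^j\eps,\dots,2\eps,\eps$, some order of splitting terminates. Hence every order terminates, after the same number of splits and with the same track. We denote this track by $\Sp_\eps(\tau)$. Clearly $\Sp_\eps\circ\Sp_{\eps'}=\Sp_\eps$ for $\eps\leq\eps'$.

The next lemma makes quantitative an argument of Penner and Harer, as presented in \cite[\S3]{Ag}.

\begin{lemma}\label{l:same}
If $\tau'$ is an unzipping of $\tau$ and all weights of $\tau'$ are at least $\eps$, then $\Sp_\eps(\tau)=\Sp_\eps(\tau')$.
\end{lemma}
\begin{proof}
All intermediate weights are at least $\eps$, so splits cause no difficulty. In a shift, a half-branch $d$ divides into three half-branches of weights $a,b,c$, in this order. The intermediate branch has weight $a+b$ in $\tau$ and $b+c$ in $\tau'$. We prove the conclusion assuming only $b\geq\eps$, by induction on the number of splits from $\tau$ to $\Sp_\eps(\tau)$.

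The two tracks have a common heavy large branch. If it is not the branch containing $d$, split it in both tracks; they still differ by the shift. Otherwise, the cusp at its other end lies at some height $p\in(0,a+b+c)$. Unzip this cusp through the configuration. This takes one or two splits in each track, all at branches of weight at least $b$. If $a\leq p\leq a+b$, the resulting tracks are equal. If not, they differ by a shift with the same middle weight $b$, and the induction applies.
\end{proof}

\subsection{Invariant tracks}
Suppose that $\rho$ splits to $f(\rho)$. No split is central, since the number of branches is preserved. Iterating, we see that $\rho$ and $\mu$ have the same complementary regions. The splits give a train track map representing $f$. Call a branch $e$ \emph{real} if the lengths of the paths $f^k(e)$ are unbounded.

\begin{lemma}\label{l:real}
If $e$ is real and $k\geq r^2+r$, then $f^k(e)$ traverses every branch. The ratio of any two weights of $\rho$ is at most $(2\lambda)^r$.
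\end{lemma}
\begin{proof}
The path $f^k(e)$ is followed by a leaf of $\mu$. By minimality it traverses every branch once $k$ is large. Images of non-real branches contain no real branch, so the real block of the incidence matrix is primitive. Its $k$-th power is positive for $k\geq r^2$, by Wielandt's bound. Every branch is reached from a real one in at most $r$ steps. This proves the first claim.

Suppose that two consecutive values $w<w'$ of the weights satisfy $w'>2\lambda w$. At each switch, the large half-branch has weight at least $w'$ exactly when one of the small ones does. So the branches of weight at least $w'$ form a proper subtrack. Their images in $f(\rho)$ have weight at least $w'/\lambda>w$, so they run only over this subtrack. By the first claim it has no real branch. But it contains a closed train path, whose iterates then have bounded length. This is impossible for a pseudo-Anosov class.
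\end{proof}

\section{Construction of the invariant train track}\label{s:constr}

\subsection{The track of a pants decomposition}
Realize $\mu$ and $P$ geodesically. Then $P$ is \emph{tight}: it is transverse to $\mu$, and in the universal cover no leaf meets a lift of a curve of $P$ twice. In each pair of pants, the arcs of $\mu$ fall into at most three parallel families, which span rectangles called \emph{bands}. The components of the complement of the bands are the \emph{cores}. A core is a hexagon, an octagon, or an annulus along $\partial S$, and at most four of its sides lie in $\mu$.

A \emph{gap} is a component of $P\setminus\mu$. It is \emph{marked} if it is a side of a core. Each component of $S\setminus\mu$ consists of cores and of \emph{strips}. A strip is a finite or infinite chain of rectangles, glued along gaps and bounded by two leaves. The \emph{depth} of a gap is the least number of such rectangles separating it from a core.

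Remove from $S$ the cores, the gaps of depth at most $L$, and the rectangles between these gaps. End each opened strip by a cusp just beyond its last removed gap. What remains is a fibered neighborhood of $\mu$, with ties tangent to $P$. We denote its track by $\tau_P(L)$, and we put $\tau_P=\tau_P(0)$. Making these tracks trivalent involves a choice, which only changes them by shifts.

The track $\tau_P$ and its weights are read from the coordinates of $\mu$, by reducing each twisting number modulo the corresponding intersection number. The track $\tau_P(L)$ is an unzipping of $\tau_P$. At each step along a strip, the position of the gap on $P$ changes by a signed sum of weights of $\tau_P$. Hence
\begin{equation}\label{e:mod}
\text{if $L$ and the weights of $\tau_P$ are moderate, then so are the weights of $\tau_P(L)$.}
\end{equation}

\subsection{Comparing two decompositions}

\begin{proposition}\label{p:compare}
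Let $P,P'$ be pants decompositions, let $K=i(P,P')$, and let $w'$ be the least weight of a band of $P'$. If $L\geq 9K+4\,i(P,\mu)/w'+2$, then $\tau_P(L)$ is an unzipping of $\tau_{P'}$.
\end{proposition}
\begin{proof}
Start with geodesic representatives. Push common components apart, and perturb so that the $K$ points of $P\cap P'$, the \emph{crossings}, avoid $\mu$. Gaps, depth and strips always refer to $P$.

\smallskip
\emph{Step 1: after an isotopy of $P'$ along the leaves, every crossing lies in a gap of depth at most $K$.}
A \emph{cluster} is a component of $(P\cup P')\setminus\mu$ containing a crossing. It is \emph{anchored} if it contains a marked gap. A cluster is connected and contains at most $K$ gaps, so the gaps of an anchored cluster have depth at most $K$. It suffices to show that the number of unanchored clusters can be lowered.

An unanchored cluster $Q$ meets no core, so it lies in a strip. By tightness each of its arcs runs from one side of the strip to the other. Choose a side, and prolong these arcs across $\mu$ on that side, along $P$ and $P'$. Let $s>0$ be the least transverse measure at which one of them reaches a crossing or a marked gap.

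Below height $s$ the prolonged arcs of $P$ meet no marked gap. So the part of the strip around $Q$ extends to a rectangle of parallel leaf segments, of height $s$. The prolonged arcs of $P'$ do not cross $P$, so they stay in this rectangle and are disjoint. No other arc lies between them, since it would run down to the strip and belong to $Q$. Two prolongations cannot meet head on below height $s$, since the leaf segment at the meeting point would close up.

We may therefore isotope $P'$ along the leaves so as to move the crossings of $Q$ from the bottom of the rectangle to the complementary region just above its top. This preserves tightness, $K$ and $\tau_{P'}$. If the obstacle was a marked gap or another cluster, the number of unanchored clusters has dropped. Otherwise $s$ is the measure of an arc that leaves $Q$ and returns to it from the other side. This arc keeps its measure, and we repeat the operation. Each repetition advances $Q$ by $s$ along $P$. Every curve of $P$ has a marked gap, so one of the first two cases eventually occurs.

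\smallskip
\emph{Step 2: a core $C'$ of $P'$ meets only gaps of depth at most $L-2$.}
Either $C'$ contains a component of $\partial S$, or its lift is bounded by at least three distinct leaves. So it is not contained in a strip, and it meets a core of $P$. As $C'$ is connected, it suffices to count the gaps that meet it.

At most $K$ of them contain a crossing. Each of the others ends on a side of $C'$ lying in $\mu$, where $P$ enters a band of $P'$. The resulting arc of $P$ in that band either ends at a crossing, or traverses the band and has measure at least $w'$. So each side accounts for at most $2K+i(P,\mu)/w'$ gaps. There are at most four sides, which gives the bound.

\smallskip
\emph{Step 3.}
By Steps 1 and 2, the fibered neighborhood $U$ of $\tau_P(L)$ avoids all crossings and all cores of $P'$. Place its cusps very close to $P$. Then each arc of $P'\cap U$ is transverse to the leaves and lies in a product rectangle of $U$. We can therefore choose the ties of $U$ to include these arcs.

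Inside a band of $P'$, the complement of $U$ consists of finitely many regions, each lying between two leaves. Extend the ties across them. This gives a system of ties for the band. Thus $U$ lies in a fibered neighborhood of $\tau_{P'}$, with each tie inside a tie.
\end{proof}

\begin{proposition}\label{p:period}
Scale $\mu$ so that the weights of $\tau_P$ are moderate, and put $\rho_\eps=\Sp_\eps(\tau_P)$. There is $\delta\geq2^{-\poly(N)}$ such that, for all $\eps\leq\delta$,
$$f(\rho_\eps)=\rho_{\eps/\lambda},$$
and all weights of $\rho_\eps$ are at least $\tfrac12\eps(2\lambda)^{-r}$.
\end{proposition}
\begin{proof}
Apply Proposition~\ref{p:compare} to $P'=f(P)$. The track $\tau_{P'}$ is $f(\tau_P)$, and its weights are those of $\tau_P$ divided by $\lambda$. By Lemma~\ref{l:size} we can take $L$ moderate. By \eqref{e:mod} and Lemma~\ref{l:size}, the least weight $\delta$ of $\tau_P(L)$ is at least $2^{-\poly(N)}$. For $\eps\leq\delta$, Lemma~\ref{l:same} gives
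$$\rho_{\eps/\lambda}=\Sp_{\eps/\lambda}(\tau_P(L))=\Sp_{\eps/\lambda}(f(\tau_P))=f(\rho_\eps).$$
The last split leading to $\rho_\eps$ leaves an adjacent branch of weight at least $\eps/2$. The lower bound on the weights now follows from Lemma~\ref{l:real}.
\end{proof}

\subsection{Computing the lamination}
For words without binary exponents, the next statement is essentially the main theorem of \cite{MSTY}. We give a different proof that covers our input. It follows the nesting argument of Masur and Minsky \cite{MM}, in the quantitative form of Gadre and Tsai \cite{GT}.

\begin{proposition}\label{p:lam}
One can compute $\lambda$, and moderate coordinates of a multiple of $\mu$, in time $\poly(N)$.
\end{proposition}
\begin{proof}
If $\xi=1$, the action on measured laminations is that of a matrix of $\mathrm{PSL}_2(\Z)$ on $\R^2/\pm1$, and we take an eigenvector. Assume $\xi\geq2$. Fix a curve $a$ of $P$, and let $b$ be a curve of $P$ or one of the curves in (D2). We claim that $x_k=i(f^k(a),b)$ satisfies a linear recurrence of order $O(\xi^2)$ for $k\geq k_0$, where $k_0=\poly(N)$.

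Apply Proposition~\ref{p:period} to a decomposition containing $b$. We obtain an invariant track $\rho$ with weights at least $2^{-\poly(N)}$, such that $b$ consists of ties and of arcs joining distinct sides of (lifted) complementary regions. The number of these ties is moderate, as their weights add up to $i(b,\mu)$. The track carries a curve that runs at most twice over each branch. We have $d(\gamma,\gamma')\leq2\log_2 i(\gamma,\gamma')+2$ for intersecting curves in the curve graph \cite{He}. So $a$ is within distance $D=\poly(N)$ of a curve carried by $\rho$.

A \emph{diagonal} joins two cusps of a complementary region of $\rho$. There are $O(\xi^2)$ diagonals. Let $PE$ be the set of curves carried by $\rho$ together with some disjoint diagonals. The image of a diagonal runs along two unzipped cusp paths and one diagonal. Hence $f(PE)\subset PE$, and $f$ acts on the weights of branches and diagonals by a single nonnegative matrix $\widehat A$ of order $O(\xi^2)$, whose block on the diagonals is a permutation matrix. Drawn as chords, the diagonals create no bigon with $b$. So on $PE$ the function $i(\cdot,b)$ is a single linear form in these weights.

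Let $\gamma\in PE$. If no iterate of $\gamma$ traversed a real branch, its weights would grow at most linearly, whereas $i(f^k(\gamma),b)$ grows exponentially. So a real branch is reached in the graph of $\widehat A$, and this takes $O(\xi^2)$ steps. By Lemma~\ref{l:real} there is $J=O(\xi^2)$ such that $f^J(\gamma)$ traverses every branch of $\rho$, for every $\gamma\in PE$.

The nesting lemma \cite[\S3]{GT} applies to any recurrent track whose complementary regions are discs or peripheral annuli. It says that a curve lies in $PE$ if it is disjoint from a curve of $PE$ that traverses every branch of the track. Applying it $D$ times gives $f^{JD}(a)\in PE$. The claim follows from the Cayley--Hamilton theorem for $\widehat A$.

Use the same $k_0$ for all $b$. By (D1) we can compute $O(\xi^2)$ consecutive terms from $x_{k_0}$ on. Linear algebra then gives the rational function $\Phi_b(z)=\sum_{k\geq0}x_{k_0+k}z^k$. Now $\lambda^{-k}x_k$ tends to $\kappa\, i(b,\mu)$, with $\kappa>0$ independent of $b$. So $1/\lambda$ is the least positive pole of $\Phi_b$, and
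$$\lim_{z\to1/\lambda}(1-\lambda z)\Phi_b(z)=\kappa\lambda^{k_0}\,i(b,\mu)\in\Q(\lambda).$$
Factoring over $\Q$, isolating roots and computing in $\Q(\lambda)$ take polynomial time. Finally we apply (D2) and clear denominators.
\end{proof}

\section{Computing the Teichm\"uller polynomial}\label{s:comp}

\subsection{Main result}
\begin{proof}[Proof of Theorem~\ref{t:main}]
Compute $\mu$ by Proposition~\ref{p:lam}, and form $\tau_P$. Label the half-branches by elements of $H_1(S,\Z)$, so that the labels along any closed path add up to its homology class. This amounts to choosing lifts of the branches and switches to the universal abelian cover. We update the labels at each move.

Let $\eps$ run through decreasing powers of $2$, starting above the largest weight. For each $\eps$, compute $\rho_\eps$ and then $\rho_{\eps/\lambda}$ by Lemma~\ref{l:fast}. Look for an isomorphism $\phi\colon\rho_\eps\to\rho_{\eps/\lambda}$ that preserves the smooth structure, the cyclic orders and the set of regions meeting $\partial S$, and that divides the weights by $\lambda$. There are $O(r)$ candidates, since $\phi$ is determined by the image of one half-branch.

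Such a $\phi$ extends to a mapping class with $\phi(\mu)=\lambda\mu$. The labels give its action on $H_1(S,\Z)$. Stop if this action is that of $f$. In that case $\phi=f$ by Lemma~\ref{l:test}, and we put $\rho=\rho_\eps$. The passage from $\rho$ to $\rho_{\eps/\lambda}=f(\rho)$ takes $O(r^3(1+\log\lambda))$ moves.

By Proposition~\ref{p:period} the search stops as soon as $\eps\leq\delta$, if not before. So there are $\poly(N)$ moves in all. The same proposition shows that every weight encountered is at least $2^{-\poly(N)}$, because splitting does not increase the least weight. Hence every twist exponent $k$ is moderate. A move multiplies the sizes of the labels, and of the coefficients of the weights, by at most $O(rk)$, or $O(1)$ for a split. So all these numbers stay moderate. This proves (1).

For (2), compute $H$ from the action on homology and project the labels to $H$. Each move gives a train track map from the new track to the old one, which is bijective on switches. We choose the new lifts compatibly with this map. Let $M_i$ be the incidence matrix over $\Z[H]$ of the $i$-th move.

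For a split at $e$, the diagonal maps to $e$, and two of the four adjacent half-branches are extended over $e$. So $M_i-\Id$ is a sum of two matrices, each with one entry in $H$ in column $e$. The two switches of $e$ have their sides exchanged.

For a $k$-th power of a twist about $C$, the map is the identity, except that each light half-branch on one side of $C$ is extended $k$ times around $C$. Let $x\in H$ be the class of $C$, oriented in the direction of this extension. Each such half-branch contributes a term $h(1+x+\dots+x^{k-1})$ to the column of each branch of $C$. The switches are fixed.

Lift $\phi$ along a spanning tree of $\rho$, and let $R$ be the monomial matrix of the lift on branches. The incidence matrix of $\tilde f$ is $A=RM_m\cdots M_1$. The matrix $B$ is the monomial matrix of the lift on switches, with the signs just described. Theorem~\ref{t:mc}(1) gives \eqref{e:main}.
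\end{proof}

\subsection{Expanding the formula}
\begin{proof}[Proof of Theorem~\ref{t:use}(2)]
Geometric sums can be evaluated by doubling, and determinants without division \cite{Ber}. The denominator of \eqref{e:main} is monic in $u$. So each coefficient of $\Theta_F$ with respect to $u$ is obtained by $\poly(N)$ ring operations from elements of $H$. Every intermediate polynomial has moderate exponents and a moderate sum of absolute values of coefficients.

Substitute $z,z^E,z^{E^2},\dots$ for a basis of $H$, where the moderate integer $E$ exceeds twice the absolute value of every exponent. It remains to recover a Laurent polynomial $\sum_e c_ez^e$ with at most $T$ terms and moderate exponents. We use a variant of the method of Garg and Schost \cite{GS}.

For a prime $p$, evaluate at $z(1+\eta)$ in $\Z[z,\eta]/(z^p-1,\eta^2)$. The result is $\sum_e c_e(1+e\eta)z^{e\bmod p}$. At most $T^2\poly(N)$ primes divide a difference of two exponents, so we try a longer initial list of primes. Those that separate the exponents are exactly those for which the part without $\eta$ has the most terms. For such a prime we read off each $c_e$ and $ec_e$.

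Now consider a braid. Realize it by the flow of a time-dependent vector field with Lipschitz constant $O(\ell)$, for $\theta\in[0,1]$, with strands $z_j(\theta)$. The classes in $H^1(M,\R)$ are represented by the closed forms
$$y\,d\theta+\frac1{2\pi}\sum_{j=1}^n s_j\,d\arg(z-z_j(\theta)),$$
where $s_j$ is constant on each cycle of the permutation. Such a form is positive on the suspension of the flow if $y>Cn\ell\max|s_j|$, for a universal constant $C$. A nonsingular closed form, nonsingular also on the boundary, lies in an open fibered cone \cite{Th}. This set of classes is connected, so it lies in the cone over $F$.

By Theorem~\ref{t:mc}(2), in these coordinates every exponent of every monomial of $\Theta_F$ is $O(n\ell d)$, with $d=O(n)$. As $H$ has rank $c$, there are $(n\ell)^{O(c)}$ terms. This number does not depend on the coordinates, and we use it as $T$.
\end{proof}

\subsection{Conjugacy}
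\begin{proof}[Proof of Corollary~\ref{c:conj}]
Let the classes be $f$ and $f'$. We may assume that they have the same stretch factor. Let $\eps$ and $\eps'$ be the thresholds found by the algorithm, and let $w$ be the least weight of $\rho'_{\eps'}$. Then $w<\eps'/2$.

Suppose that $\psi f\psi^{-1}=f'$. Then $\mu'=\kappa\,\psi(\mu)$ for some $\kappa>0$. Replacing $\psi$ by $\psi f^j$, we can assume that $\eps/\lambda<\eps'/\kappa\leq\eps$. By Proposition~\ref{p:compare} and Lemma~\ref{l:same}, the tracks at small thresholds do not depend on the pants decomposition. By periodicity, $\psi$ therefore maps $\rho_{\eps'/\kappa}$ to $\rho'_{\eps'}$ and multiplies weights by $\kappa$.

So $w/\kappa$ is a weight of $\rho_\eta$ for every $\eta\in[\eps'/2\kappa,\eps'/\kappa]$, since light branches are never split. One such $\eta$ has the form $2^{-j}\eps$ with $0\leq j\leq1+\log_2\lambda$. This leaves $\poly(N)$ candidates for $\kappa$.

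For each candidate in the above range, compute $\rho_{\eps'/\kappa}$, and try the $O(r)$ isomorphisms to $\rho'_{\eps'}$ that multiply weights by $\kappa$ and extend to $S$. By Lemma~\ref{l:test}, such a map conjugates $f$ to $f'$ exactly when it does so on homology. For braids, we also require that it preserve the outer boundary and that the two exponent sums agree. This accounts for the center of the braid group.
\end{proof}

\section{Topology and stretch factor of a fiber}\label{s:fiber}

We prove Theorem~\ref{t:use}(1). Write $y=\alpha(u)$. Form the graph whose vertices are the branches of $\rho$, with an edge from $e$ to $e'$ for each monomial $h$ of $A_{ee'}$. Give this edge the \emph{degree} $\alpha(h)-y$.

\subsection{The fibered cone}
\begin{proposition}\label{p:cone}
The class $\alpha$ lies in the open cone over $F$ if and only if every cycle of the graph has negative degree. In that case the denominator of \eqref{e:main} specializes to a Laurent polynomial whose roots have modulus $1$.
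\end{proposition}
\begin{proof}
Consider a cycle of length $k$ whose labels have product $h$. It gives a lift of $f^k$ to the universal cover that maps the set of leaves through some branch into itself, contracting the transverse measure. This lift fixes a leaf or a singularity of the foliation. So a positive power of $u^kh^{-1}$ is the class of a closed orbit. If $\alpha$ lies in the cone, Fried's theorem gives $\alpha(h)-ky<0$.

Conversely, suppose that all cycles have negative degree. Then $\alpha$ attains its maximum, over the monomials of $\det(u\cdot\Id-A)$, only at the leading power of $u$. Initial forms are multiplicative, so the same holds for both factors $\Theta_F$ and $\det(u\cdot\Id-B)$. Theorem~\ref{t:mc}(2) places $\alpha$ in the cone. Moreover $\det(u\cdot\Id-B)$ is a product of binomials $u^k\pm h$, and we have just seen that $ky>\alpha(h)$ for each of them.
\end{proof}

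There is no cancellation in $RM_m\cdots M_1$. So the largest degree of an edge from $e$ to $e'$ is found by evaluating this product in the $(\max,+)$ semiring. The first $r$ powers of the resulting matrix detect any cycle of nonnegative degree. This decides membership in polynomial time.

\subsection{The stretch factor}
Let $\alpha$ lie in the cone. Let $A(x)$ be the matrix obtained by giving each edge the weight $\exp(x\cdot\text{degree})$, and let $\varphi(x)$ be its spectral radius. We have $\varphi(0)=\lambda$.

A simple cycle has degree at most $-1$ and length at most $r$. So a shortest path computation gives a potential on the vertices that makes every degree at most $-1/r$. After the corresponding diagonal conjugation, the entries of $A(x)$ are at most those of $A(0)$ for $x\geq0$, and
$$\varphi(x+x')\leq e^{-x'/r}\varphi(x)\qquad(x'\geq0).$$
By Theorem~\ref{t:mc}(3) and Proposition~\ref{p:cone}, $\log\lambda(\alpha)$ is the unique solution of $\varphi(x)=1$. It lies in $(0,r\log\lambda]$.

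The product formula involves no subtraction. Floating point arithmetic with polynomially many digits, in both mantissa and exponent, therefore computes the conjugated matrix with exponentially small error. Its entries are at most $2^{\poly(N)}$ and its order is at most $r$, so we also obtain $\varphi(x)$ with exponentially small error. By the displayed inequality, bisection finds $\log\lambda(\alpha)$ to within $2^{-p}$ in polynomial time.

\subsection{Boundary components and singularities}
We argue as in \cite[\S6]{LV}. Each move unzips the cusps of one lifted track to those of the next. Following them through the $m$ moves gives the action of $\tilde f$ on cusps, and hence on complementary regions. A cycle of cusps, of length $k$ and label $h$, traces a closed curve of class $u^kh^{-1}$. This curve lies on a boundary torus of $M$, or on a small torus around a singular orbit.

Let $V$ be one of these tori. The image of $H_1(V,\Z)$ in $G$ is generated by the class of the boundary of the corresponding region and by the class of its first return. Both are read from the labels. For primitive $\alpha$ in the cone, the fiber meets $V$ in $n_V$ curves, where $n_V$ is the greatest common divisor of the values of $\alpha$ on these two classes.

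The fiber is a cross-section of the flow. So its total number of prongs at $V$ is the sum of $\alpha(u^kh^{-1})$ over the cycles of cusps on $V$. The flow permutes the $n_V$ curves transitively, so each has the same number $p_V$ of prongs. This gives the boundary components and the singularities. The genus $g_\alpha$ follows from the Euler--Poincar\'e formula $2-2g_\alpha=\sum_Vn_V(1-p_V/2)$. This completes the proof of Theorem~\ref{t:use}.

\section{An infinite family of braids}\label{s:hard}

In this section $\sigma_1,\dots,\sigma_{n-1}$ are the Artin generators and $\epsilon_i=(-1)^i$. We consider positive words in the pure braids $\sigma_i^{2\epsilon_i}$ in which every letter occurs. They are pseudo-Anosov by Penner's construction \cite{Pe1}. The group $H$ has a basis $t_1,\dots,t_n$ of loops around the punctures.

\subsection{Invariant train track}
Surround each puncture by a monogon with one switch, pointing up at even punctures and down at odd ones. Join the switches of punctures $i$ and $i+1$ by a real edge $e_i$. Any two consecutive edges form a copy of the track for $3$-braids in \cite{LV}, possibly rotated by $\pi$. The real edges form a tree, which we lift as a whole.

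The twist $\sigma_i^{2\epsilon_i}$ preserves this track. Lift it so that it is the identity outside the twisting curve. It translates $e_i$ and its two monogons by $(t_it_{i+1})^{\epsilon_i}$. It prolongs $e_{i-1}$ around puncture $i$, along $e_i$, around puncture $i+1$ and back along $e_i$. It acts on $e_{i+1}$ symmetrically.

Put $z_i=t_i^{\epsilon_i}$. The matrix $G_i$ of the twist on real edges is then the identity outside column $i$, where
$$(G_i)_{i-1,i}=z_i+\frac{z_i}{z_{i+1}},\qquad (G_i)_{i,i}=\frac{z_i}{z_{i+1}},\qquad (G_i)_{i+1,i}=\frac1{z_{i+1}}+\frac{z_i}{z_{i+1}}.$$
For $n=3$ these are the matrices of \cite[\S5]{LV}.

The track has the same complementary regions as $\mu$: every region contains a boundary component, and no leaf of a pseudo-Anosov foliation joins two singularities. Each monogon is translated together with its switch, so their contributions cancel in Theorem~\ref{t:mc}(1). Thus $\Theta_F=\det(u\cdot\Id-W)$, where $W$ is the product of the $G_i$ along the word. In particular, the coefficient of $u^{n-2}$ is $-\operatorname{tr}W$.

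\subsection{Permanents}
\begin{proof}[Proof of Theorem~\ref{t:hard}]
Let $Z$ be a $q\times q$ matrix of zeros and ones with no zero row. Put $n=2q+4$, $\nu=n-1$ and $I_j=\{2k+2: Z_{jk}=1\}$. Consider the braid, of length $O(q^2)$, for which
$$W=\prod_{j=1}^q U\,T_j\,U\,D,\qquad U=G_2G_3\cdots G_\nu,\quad T_j=\prod_{i\in I_j}G_i,\quad D=G_{\nu-1}\cdots G_2G_1.$$
The trace of $W$ is a sum over closed walks on $\{1,\dots,\nu\}$. At a letter $G_i$, the walker either stays or steps from $i\pm1$ to $i$.

Grade monomials by their total degree in the $z_i$. The top term is $z_i$, of degree $1$, for a step to the right into $i$. It is $z_i/z_{i+1}$, of degree $0$, for a step to the left into $i$. Staying has degree $0$. A closed walk makes as many steps in each direction. So the top part of $\operatorname{tr}W$ comes from the walks with the most steps to the left.

A block $U$ allows at most one step to the left, and only as its first step. A block $T_j$ allows at most one step, since its indices are even. In a block $D$, no step to the right can follow a step to the left.

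Now consider a block $D$ together with the block $U$ that follows it cyclically. If $U$ steps to the left, then $D$ ended at a position at least $3$, and the two blocks have at most $\nu-2$ such steps. Otherwise they have at most $\nu-1$, with equality exactly when $D$ takes the walker from $\nu$ to $1$.

Hence a walk makes at most $q(\nu+1)$ steps to the left. Equality holds exactly when each factor $UT_jUD$ is traversed as follows, for some $i\in I_j$. The walker climbs from $1$ to $i+1$ during the first $U$, and steps to $i$ during $T_j$. It then steps to $i-1$ and climbs to $\nu$ during the second $U$, and descends to $1$ during $D$.

Such a walker never sits at $k$ when the letter $G_k$ is read. So the top term of this part of the walk is the product over its steps, namely $z_1\cdots z_{\nu-1}\cdot z_{i-1}z_i$. The top homogeneous part of $\operatorname{tr}W$ is therefore
$$(z_1\cdots z_{\nu-1})^q\ \prod_{j=1}^q\ \sum_{k=1}^q Z_{jk}\,z_{2k+1}z_{2k+2}.$$

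It follows that the coefficient of $u^{n-2}(z_1\cdots z_{\nu-1})^q\,z_3z_4\cdots z_{2q+2}$ in $\Theta_F$ is minus the permanent of $Z$. Computing the permanent of a matrix of zeros and ones is $\#\mathrm P$-hard \cite{Va}. When all entries of $Z$ equal $1$, the displayed polynomial has $\binom{2q-1}{q}\geq2^{q-1}$ terms.
\end{proof}

\begin{remark}
By Theorem~\ref{t:use}(2), the number of cycles must be unbounded in such examples. With binary exponents the output is already exponential on three strands: for $\sigma_1^{-2}\sigma_2^{2k}$, the trace of $G_1G_2^k$ has at least $k$ terms. We do not determine the complexity of a single coefficient on a fixed surface of positive genus.
\end{remark}

\end{document}
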